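# Krohn–Rhodes complexity: no elementary algorithm in general, and an exact formula for flow semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Krohn–Rhodes complexity of a finite semigroup cannot be computed from its multiplication table in time bounded by a tower of exponentials of fixed height. It cannot be approximated in such time either, to within any function of the true value. In contrast, we determine the complexity of the flow semigroup of every finite digraph, by a formula that can be evaluated in linear time. This solves all three problems of Horváth, Nehaniv and Podoski. It also disproves Rhodes's conjecture on these semigroups and identifies all counterexamples.

## 1. Introduction

The *complexity* $c(S)$ of a finite semigroup $S$ is the least $k$ such that $S$ divides a wreath product of transformation semigroups
$$A_k\wr G_k\wr\cdots\wr A_1\wr G_1\wr A_0,$$
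where the $G_i$ are finite groups and the $A_i$ are finite and aperiodic [KR]. The complexity of an automaton is that of its transition monoid.

### The general problem

Computing $c$ has been a central problem of finite semigroup theory since the 1960s. Margolis, Rhodes and Schilling have announced that it is computable [MRS]. Little was known about the cost. Cho and Huynh [CH] proved that deciding whether an automaton has complexity $0$ is PSPACE-complete. For multiplication tables that question is easy, and we know of no earlier result excluding a polynomial-time algorithm for $c$, even conditionally.

Put $\exp_0(m)=m$ and $\exp_{k+1}(m)=2^{\exp_k(m)}$. Let $k$-EXPSPACE be the class of problems decidable in space $\exp_k(\mathrm{poly})$, so that $0$-EXPSPACE is PSPACE.

**Theorem A.** *Fix $k\ge0$, $b\ge k+2$ and a problem $\Pi\in k$-EXPSPACE. From an instance $x$ one can compute, in polynomial time, a deterministic automaton $\mathcal B_x$ and the multiplication table of a monoid $S_x$ such that:*

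- *if $x\in\Pi$, then $c(\mathcal B_x)\le k$ and $c(S_x)\le k+1$;*
- *if $x\notin\Pi$, then $c(\mathcal B_x)\ge b$ and $c(S_x)\ge b$.*

Thus, for multiplication tables, deciding $c(S)\le1$ is PSPACE-hard, deciding $c(S)\le2$ is EXPSPACE-hard, and so on. Call a bound *elementary* if it is at most $\exp_j$ for some fixed $j$.

**Corollary A.** *Let $F:\mathbb N\to\mathbb N$ be any function. No algorithm with elementary running time computes, from the multiplication table of $S$, a number between $c(S)$ and $F(c(S))$. Moreover, there is no elementary bound in $|S|$ on the degrees of the factors needed in a decomposition of $S$ with $c(S)$ groups.*

These statements are unconditional and do not use [MRS].

### Flow semigroups

For vertices $u\neq v$, let $e_{uv}$ send $u$ to $v$ and fix all other vertices. The *flow semigroup* $S_D$ of a digraph $D$ is generated by the maps $e_{uv}$ for the arcs $uv$ of $D$. We include the identity, which does not affect complexity. A graph is treated as a digraph with both orientations of each edge.

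Rhodes conjectured that $c(S_D)=n-2$ for every strongly connected antisymmetric digraph on $n$ vertices [R, Conjecture 6.51i(1)]. Horváth, Nehaniv and Podoski [HNP] proved $c=n-2$ for 2-vertex connected graphs and $n-3\le c\le n-2$ for 2-edge connected graphs. They asked for the value for 2-edge connected graphs, for the bowtie (two triangles sharing a vertex), and ultimately for all graphs and digraphs.

Call a triangle *pendant* if at least two of its vertices have degree $2$.

**Theorem B.** *For a finite digraph $D$, the number $c(S_D)$ is the maximum of $c(S_\Gamma)$ over the underlying graphs $\Gamma$ of the strong components of $D$. For a connected graph $\Gamma$ on $n$ vertices, $c(S_\Gamma)$ is given by the first applicable line below.*

| Line | Condition on $\Gamma$ | $c(S_\Gamma)$ |
|---|---|---|
| 1 | It is a path | $0$ |
| 2 | It has a cycle of length at least $4$ | $n-2$ |
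| 3 | It has a vertex of degree at least $4$, or a non-pendant triangle | $n-3$ |
| 4 | It has a vertex of degree $3$ that lies in no triangle and is adjacent to at most one leaf | $n-4$ |
| 5 | It has two vertices of degree $3$ | $2$ |
| 6 | None of the above | $1$ |

Line 2 says that some block has at least four vertices. So the formula can be evaluated in linear time from the strong components, blocks and degrees.

The underlying graph of a strongly connected antisymmetric digraph has no cut edge, which gives the following.

**Corollary B.** *Rhodes's conjecture fails, for $n\ge3$, exactly when the underlying graph has at least two blocks and all its blocks are triangles. The complexity is then $n-3$. In particular, the bowtie has complexity $2$.*

### Methods and credit

Theorem A comes from a compression step. It shrinks a succinctly described automaton exponentially, raises its complexity by at most one, and keeps large complexity large. This step can be iterated.

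Checking a computation one tape cell at a time is due to Kozen [K], and arranging the checks in a cycle of prime length is due to Cho and Huynh [CH]. Hiding transitions in tags appears in Place and Zeitoun [PZ] and, for complexity one, in Margolis and Rhodes [MR]. Lemma 1 is a form of the "tie your shoes" argument behind the Presentation Lemma [RS, §4.14].

The trackers used for Theorem B are a concrete form of the flows of [HRS]. The subgroup chain in Lemma 5 is a chain of critical dependencies in the sense of Derets and Nehaniv (see [N, Theorem 2.3]). We derive the bound we need directly from the Rhodes–Tilson theorem.

## 2. Conventions and standard facts

Maps act on the right, and all semigroups except free ones are finite. An *automaton* $\mathcal A$ is a finite set on which letters act as partial maps. Its transition monoid $M(\mathcal A)$ is unchanged if we complete it with a sink.

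An element $s$ is *aperiodic* if $s^N=s^{N+1}$ for some $N$. For a partial map, this means that every periodic point is fixed.

For a regular language $L$, let $c(L)$ be the complexity of its syntactic monoid. This monoid divides every monoid recognizing $L$. So if $c(L)\ge t$, every homomorphism into a monoid of complexity less than $t$ identifies a word in $L$ with a word outside $L$.

We use the following results from [RS, Chapter 4].

**(F1)** Complexity is monotone under division and unchanged by adjoining an identity or a zero. We have $c(S\times T)=\max(c(S),c(T))$, and $c(G\wr T)\le c(T)+1$ for a group $G$. The full transformation monoid on $m$ points has complexity $m-1$.

**(F2) Fundamental Lemma** [RS, §4.9]. An aperiodic relational morphism from $S$ to $T$ implies $c(S)\le c(T)$. We use it in this form. Let $\phi:\Sigma^*\to S$ and $\theta:\Sigma^*\to T$ be homomorphisms, with $\phi$ onto. If $\phi(w)$ is aperiodic whenever $\theta(w)$ is idempotent, then $c(S)\le c(T)$.

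**(F3) Ideal Theorem** [RS, 4.9.17]. If $I$ is an ideal of $S$, then $c(S)\le c(I)+c(S/I)$.

**(F4) Depth bound** [RS, 4.9.15]. Complexity is at most the largest size of a chain of $\mathcal J$-classes containing nontrivial groups. Hence a semigroup of partial maps of rank at most $r$, where $r\ge1$, has complexity at most $r-1$.

**(F5) Rhodes–Tilson bound** [RS, 4.12.8 and 4.12.14]. Let $K(S)$ be the set of elements related to $1$ by every relational morphism from $S$ to a finite group. If $S$ is not aperiodic and is generated by a $\le_{\mathcal L}$-chain of elements, then $c(S)\ge c(K(S))+1$.

It follows from the definition that $K(S)$ is a subsemigroup containing all idempotents, that it is monotone in $S$, and that it meets every subgroup of $S$ in a normal subgroup.

## 3. Proof of Theorem A

### 3.1 Dials

Let $p$ be a prime. A *dial* is an automaton with distinct marked states $o_i$, $i\in\mathbb Z_p$. A word $w$ has *shift* $s$ if $o_iw=o_{i+s}$ for all $i$. The *language* of the dial is $\{w:o_0w=o_0\}$.

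For $t\ge1$, a dial with alphabet $\Lambda$ is *$t$-opaque* if, for every homomorphism $\psi$ from $\Lambda^*$ to a monoid of complexity less than $t$, some word $w$ of shift $1$ has $\psi(w)$ idempotent.

It is enough that $\psi(w)$ be aperiodic, since we can replace $w$ by $w^{Np+1}$ for large $N$. In particular, every dial with a word of shift $1$ is $1$-opaque.

The language of a $t$-opaque dial has complexity at least $t$, because for a word $w$ of shift $1$ it contains $w^p$ but not $w$.

**Lemma 1.** *Suppose that, for every homomorphism $\eta$ from $\Lambda^*$ to a monoid of complexity less than $t$, there are words $u,v,y,z$ such that $\eta(u)=\eta(v)$, the word $uz$ has shift $1$, and $vz,uy,vy$ have shift $0$. Then the dial is $(t+1)$-opaque.*

*Proof.* Let $\psi:\Lambda^*\to M$ with $c(M)\le t$. Then $M$ divides $A\wr(G\wr T)$ with $A$ aperiodic, $G$ a group and $c(T)<t$. Write $G\wr T=H\rtimes T$, where $H$ is a direct power of $G$. Lift the images of the letters to $A\wr(G\wr T)$ and project. This gives a homomorphism
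$$\theta:\Lambda^+\to H\rtimes T.$$
An element of $A\wr(G\wr T)$ projecting to an idempotent is aperiodic. So $\psi(w)$ is aperiodic whenever $\theta(w)$ is idempotent. Let $\eta:\Lambda^*\to T^1$ be the second coordinate of $\theta$, and choose $u,v,y,z$ for $\eta$.

Let $W$ be the semigroup of nonempty words that have a shift. Choose an idempotent $f$ in the minimal ideal of $\theta(W)$. Then $f\theta(W)f$ is a group with identity $f$, say of order $m$. Choose $x\in W$ with $\theta(x)=f$. Replacing $x$ by $x^p$, we may assume that it has shift $0$. The words
$$w_1=xuzx,\qquad w_2=xvzx,\qquad w_3=xuyx,\qquad w_4=xvyx$$
all map into this group, and their shifts are $1,0,0,0$.

The group $H$ acts on $H\rtimes T$ by left multiplication in the first coordinate, and this action commutes with right multiplication. Since $\eta(xu)=\eta(xv)$, we have $\theta(xu)=\gamma\cdot\theta(xv)$ for some $\gamma\in H$. Consequently
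$$\theta(w_1)\theta(w_2)^{-1}=\gamma\cdot f=\theta(w_3)\theta(w_4)^{-1}.$$
The word $w=w_1w_2^{m-1}w_4w_3^{m-1}$ therefore satisfies $\theta(w)=f$. It has shift $1$, and $\psi(w)$ is aperiodic. ∎

### 3.2 The main construction

Let $L\subseteq\Sigma^*$ be regular, and let $\square$ be a new letter. A *checker* for $L$ consists of:

- a set $\Delta$ of *instructions*, identified with $\{1,\dots,|\Delta|\}$, and a labelling $\pi:\Delta\to\Sigma\cup\{\square\}$;
- a prime $p\ge|\Delta|$;
- aperiodic automata $\mathcal C_i$ over $\Delta$, for $i\in\mathbb Z_p$, each with an initial state $o_i$ and with a *verdict* $0$ or $1$ attached to some of its states.

Call $r\in\Delta^*$ a *run* if every $o_ir$ is defined and has a verdict. Let $\bar r\in\Sigma^*$ be $\pi(r)$ with the letters $\square$ erased. We require:

**(C1)** For any $r\in\Delta^*$, all those states $o_ir$ that are defined and have a verdict have the same verdict.

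**(C2)** A run $r$ has verdict $1$ if and only if $\bar r\in L$.

**(C3)** There is an $N$ such that, for every $a_1\cdots a_l\in\Sigma^*$, some run has label $\square^Na_1\square^N\cdots a_l\square^N$.

From a checker we build dials $\mathcal A_1,\mathcal A_2,\dots$, with marked states written $o_i^t$.

The dial $\mathcal A_1$ is the disjoint union of the $\mathcal C_i$, with $o_i^1=o_i$ and two new letters $z_0,z_1$. The letter $z_\varepsilon$ sends a state of $\mathcal C_i$ with verdict $v$ to $o_{i+\varepsilon v}$. It is undefined on states without a verdict.

The states of $\mathcal A_{t+1}$ are pairs $(\alpha,\tau)$, where $\alpha$ is a state of $\mathcal A_1$ and the *tag* $\tau$ is a state of $\mathcal A_t$. Its alphabet is the disjoint union of $\Sigma\cup\{\square,z_0,z_1\}$ and a copy of the alphabet of $\mathcal A_t$. The letters of this copy are *tag letters*, and they act on $\tau$ alone. The other letters act by
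$$(\alpha,o^t_\delta)\,\pi(\delta)=(\alpha\delta,o^t_0)\quad(\delta\in\Delta),\qquad(\alpha,o^t_0)\,z_\varepsilon=(\alpha z_\varepsilon,o^t_0),$$
and are undefined otherwise. The marked states are $o_i^{t+1}=(o_i,o_0^t)$.

Thus the tag selects an instruction, while the letter that executes it shows only its label.

**Proposition 2.** *For every $t\ge1$:*

*(a) $c(\mathcal A_t)\le c(L)+1$, and $c(\mathcal A_t)=0$ if $L=\varnothing$.*

*(b) If $c(L)\ge t$, then $\mathcal A_t$ is $t$-opaque.*

*(c) The numbers $m_t=|M(\mathcal A_t)|$ satisfy $m_{t+1}\le m_t+(|\Sigma|+3)(m_1+1)m_t^2$.*

*Proof of (a).* Let $\mathcal D$ be the minimal complete automaton of $L$, with initial state $d_0$. Let $v(d)$ be $1$ if $d$ is accepting and $0$ otherwise. Define an automaton $\mathcal K$ on $\mathbb Z_p\times\mathcal D$ by
$$(j,d)a=(j,da)\ \ (a\in\Sigma),\qquad(j,d)\square=(j,d),\qquad(j,d)z_\varepsilon=(j+\varepsilon v(d),d_0).$$
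Adjoining the constant maps to $M(\mathcal D)$ does not raise its complexity, by (F3). So $c(\mathcal K)\le c(L)+1$ by (F1). If $L=\varnothing$, then $M(\mathcal K)$ is trivial. We show that $c(\mathcal A_t)\le c(\mathcal K)$. Put $\pi(z_\varepsilon)=z_\varepsilon$.

**Claim.** *If $w$ is a word over $\Delta\cup\{z_0,z_1\}$ and $\pi(w)$ acts idempotently on $\mathcal K$, then $w$ acts aperiodically on $\mathcal A_1$.*

If $w\in\Delta^*$, this follows from the aperiodicity of the $\mathcal C_i$. Otherwise write $w=w_1w_2$, where $w_1$ ends in $z_0$ or $z_1$, and put
$$w'=w_2w_1=r_1z_{\varepsilon_1}\cdots r_lz_{\varepsilon_l},\qquad r_j\in\Delta^*.$$
Since $w^{m+1}=w_1(w')^mw_2$, it suffices to show that $w'$ acts aperiodically.

The periodic points of $w'$ are marked states. By (C1), each block $r_jz_{\varepsilon_j}$ translates all marked states on which it is defined by the same amount. Hence so does $w'$, say by $s\in\mathbb Z_p$.

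Suppose that $w'$ has a periodic point that is not fixed. Then $s\ne0$. As $p$ is prime, the cycle of that point contains every marked state. Each block is therefore defined on all marked states, so each $r_j$ is a run. By (C2),
$$s=\sum_{j:\ \bar r_j\in L}\varepsilon_j.$$
Thus $\pi(w')$ sends each state $(j,d_0)$ of $\mathcal K$ to $(j+s,d_0)$. The word $\pi(w_1)$ sends every state to one of this form. But the labels of $w_1w'=ww_1$ and $w_1(w')^2=w^2w_1$ act identically on $\mathcal K$. Hence $s=2s$, a contradiction. This proves the Claim.

The Claim and (F2) give $c(\mathcal A_1)\le c(\mathcal K)$.

For the inductive step, define a homomorphism $\theta$ from the words of $\mathcal A_{t+1}$ to $M(\mathcal K)\times M(\mathcal A_t)$. Tag letters act only in the second factor, and all other letters only in the first. Suppose $\theta(w)$ is idempotent. If $w$ consists of tag letters, it acts idempotently on $\mathcal A_{t+1}$.

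Otherwise all states in the image of $w$ have the same tag $\tau$, because non-tag letters reset the tag. The successive tags met while reading $w$ from $(\alpha,\tau)$ do not depend on $\alpha$. So on states with tag $\tau$, either $w$ is nowhere defined, or it acts on the first coordinate as one fixed word $\tilde w$ over $\Delta\cup\{z_0,z_1\}$. The word $\pi(\tilde w)$ is $w$ with its tag letters erased, so it acts idempotently on $\mathcal K$. By the Claim, every periodic point of $w$ is fixed.

Now (F2) gives $c(\mathcal A_{t+1})\le\max(c(\mathcal K),c(\mathcal A_t))=c(\mathcal K)$.

*Proof of (b).* If $c(L)\ge1$, then $L\ne\varnothing$, so some run $r$ has verdict $1$. The word $rz_1$ has shift $1$, and $\mathcal A_1$ is $1$-opaque.

Suppose $c(L)\ge t+1$. By induction, $\mathcal A_t$ is $t$-opaque. We check the hypothesis of Lemma 1 for $\mathcal A_{t+1}$.

Let $\eta$ map its words to a monoid of complexity less than $t$. There is a tag word $g$, of shift $1$ in $\mathcal A_t$, with $e=\eta(g)$ idempotent. For $r\in\Delta^*$, obtain $\hat r$ by replacing each instruction $\delta$ with $g^\delta\pi(\delta)$. Then
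$$(\alpha,o_0^t)\,\hat r=(\alpha r,o_0^t).$$
Define a homomorphism $\eta'$ on $\Sigma^*$ by $\eta'(a)=e\eta(a)(e\eta(\square))^N$. A run $r$ as in (C3) satisfies
$$\eta(\hat r)=(e\eta(\square))^N\,\eta'(\bar r).$$
Since $c(L)\ge t$, the map $\eta'$ identifies a word in $L$ with a word outside $L$. Let $r$ and $r'$ be their runs from (C3), with verdicts $1$ and $0$. Then $u=\hat r$, $v=\hat r'$, $y=z_0$ and $z=z_1$ satisfy the hypothesis of Lemma 1.

*Proof of (c).* Tag words give $m_t$ maps. Any other word has the form $xawx'$, where $x,x'$ are tag words, $a$ is a non-tag letter, and $w$ is empty or ends in a non-tag letter. After $xa$ the tag is $o_0^t$. On states with this tag, $w$ either is nowhere defined or restores the tag and acts on the first coordinate as an element of $M(\mathcal A_1)$. Counting the possible actions of the four factors gives the bound. ∎

### 3.3 From automata to multiplication tables

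**Lemma 3.** *Fix $b\ge1$. From a deterministic automaton recognizing $L$ one can compute, in polynomial time, the multiplication table of a monoid $S$ such that $c(S)\le c(L)+1$, and $c(S)\ge b$ if $c(L)\ge b$.*

*Proof.* Complete the automaton. Let $\Delta$ be its set of transitions $(q,a,q')$, labelled by their letters $a$. Let $p$ be the least prime with $p\ge|\Delta|$.

Each $\mathcal C_i$ is a copy of the state set, with the given initial state. The instruction $(q,a,q')$ sends $q$ to $q'$ and is undefined elsewhere. Accepting states have verdict $1$ and all others have verdict $0$. Nonempty words act with rank at most one, so $\mathcal C_i$ is aperiodic. This is a checker with $N=0$.

Write $(i,q)$ for the copy of $q$ in $\mathcal C_i$. In $\mathcal A_1$, the first letter of a word sends its whole domain to copies of a single state $q$. On these copies, the rest of the word is either nowhere defined or of the form $(i,q)\mapsto(i+s,q')$. Hence $m_1$ is polynomially bounded.

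By Proposition 2(c), so is the order of $S=M(\mathcal A_b)$. As $\mathcal A_b$ has polynomial size, we can list $S$ and its table in polynomial time by closing the generators under composition. Parts (a) and (b) give the bounds on $c(S)$. ∎

### 3.4 Compression

Let $(L_x)$ be a family of languages over one fixed alphabet $\Sigma$, indexed by binary strings $x$. Call it *$j$-streamable* if there are a polynomial $P$ and a deterministic Turing machine with one work tape that behave as follows.

Some control states are *ready*, and each of these carries a verdict. The machine starts with $x$ on its tape. In a ready state it waits for a letter of $\Sigma$, and it consumes letters only in such states. After consuming any word $w$, including the empty word, it reaches a ready state, whose verdict is $1$ exactly when $w\in L_x$. It uses only the first $\exp_j(P(|x|))$ cells, where $P(m)>m$.

Each $L_x$ is then regular.

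**Lemma 4.** *Fix $b\ge1$, and let $(L_x)$ be $j$-streamable. There are dials $\mathcal B_x$, with languages $L'_x$, such that:*

1. *$c(\mathcal B_x)\le c(L_x)+1$, and $c(\mathcal B_x)=0$ if $L_x=\varnothing$;*
2. *$c(L'_x)\ge b$ if $c(L_x)\ge b$;*
3. *if $j=0$, then $\mathcal B_x$ is computable from $x$ in polynomial time;*
4. *if $j\ge1$, then $(L'_x)$ is $(j-1)$-streamable.*

*Proof.* Let $\Delta$ be the set of transitions of the machine. Each specifies the old and new control states, the scanned and written symbols, and the head movement. Label it by the letter it consumes, or by $\square$ if it consumes none. For each ready state and each scanned symbol, add an idle instruction, labelled $\square$, that changes nothing.

Let $p$ be the least prime that is at least $|\Delta|$ and at least $\exp_j(P(|x|))$. By Bertrand's postulate, $p=O(\exp_j(P(|x|)))$.

For $0\le i<p$, the states of $\mathcal C_i$ are triples $(q,h,\gamma)$. Here $q$ is a control state, $h\in\{0,\dots,p-1\}$ is a head position, and $\gamma$ is the content of cell $i$. An instruction applies if:

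- its old control state is $q$;
- it keeps the head in range;
- in the case $h=i$, its scanned symbol is $\gamma$.

It updates $q$ and $h$, and it overwrites $\gamma$ if $h=i$. The state $o_i$ is taken from the initial configuration on $x$. A triple has the verdict of $q$, if $q$ has one.

Each $\mathcal C_i$ is aperiodic. Indeed, a nonempty word $r$ determines the final control state and translates the head by a fixed integer. If $r$ has a cycle, that integer is $0$, so $q$ and $h$ are constant along the cycle. For these $q$ and $h$, the word either leaves $\gamma$ alone or overwrites it with a fixed symbol. So the cycle has length one.

Condition (C1) holds because all the $\mathcal C_i$ follow the same control state. Suppose every $o_ir$ is defined. Then at each step, the automaton for the cell under the head checks the scanned symbol. By induction on its length, $r$ is a true computation with idle steps inserted. This gives (C2). The time needed to become ready is bounded by the number of configurations, so padding with idle steps gives (C3).

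Let $\mathcal B_x$ be the dial $\mathcal A_b$ of this checker. Proposition 2 gives statements 1 and 2.

The alphabet of $\mathcal B_x$ depends only on the machine and on $b$. A state is a $b$-tuple of quadruples $(i,q,h,\gamma)$. There are $O(p^{2b})$ states, each described by $O(\log p)$ bits. A transition requires a bounded number of comparisons, increments, decrements and resets of integers below $p$, and look-ups of symbols of $x$. This proves statement 3.

If $j\ge1$, then $\log p=O(\exp_{j-1}(P(|x|)))$. In this much space a machine can keep $x$, find $p$ by trial division, and store and update the current state of $\mathcal B_x$. This proves statement 4. ∎

### 3.5 Completing the proofs

*Proof of Theorem A.* Fix a regular language $R$ with $c(R)\ge b$. For example, take the words over the full transformation monoid on $b+1$ points whose product fixes a chosen point. Put
$$L_x=\varnothing\ \text{ if }x\in\Pi,\qquad L_x=R\ \text{ if }x\notin\Pi.$$
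This family is $k$-streamable, since the machine can decide $\Pi$ before it reads any letter.

Apply Lemma 4 a total of $k+1$ times, each time to the languages produced by the previous application. The last application gives automata $\mathcal B_x$ computable in polynomial time.

If $x\in\Pi$, the first application gives complexity $0$ and each later one adds at most $1$. So $c(\mathcal B_x)\le k$. If $x\notin\Pi$, all the successive languages have complexity at least $b$, and hence $c(\mathcal B_x)\ge b$. Lemma 3, applied to $\mathcal B_x$, gives $S_x$. ∎

*Proof of Corollary A.* Suppose such an algorithm runs in time $\exp_j$. Given $k$, choose $b$ larger than $k+1$ and than $F(0),\dots,F(k+1)$. The output on $S_x$ is less than $b$ exactly when $x\in\Pi$. So every problem in $k$-EXPSPACE is decidable in time $\exp_j(\mathrm{poly})$. For $k=j+1$, this contradicts the space hierarchy theorem.

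By (F4), an optimal decomposition has at most $2|S|+1$ factors. Given an elementary bound on their degrees, exhaustive search would therefore compute $c(S)$ in elementary time. ∎

## 4. Theorem B: lower bounds

Let $\Gamma$ be a connected graph with vertex set $V$, and let $n=|V|$. For nonempty $X\subseteq V$, let $M_X$ be the monoid of maps $X\to X$ that are restrictions of elements of $S_\Gamma$. Let $G_X$ be its group of units.

Define a graph $\Gamma_X$ on $X$ by joining $x$ and $y$ when $e_{xy},e_{yx}\in M_X$. This holds whenever $x$ and $y$ are joined in $\Gamma$ by a path with no interior vertex in $X$, as we can collapse along that path. So $\Gamma_X$ is connected. Conjugation shows that $G_X$ acts on $\Gamma_X$ by automorphisms. Since $M_X$ divides $S_\Gamma$,
$$c(S_\Gamma)\ge c(S_{\Gamma_X}).\tag{1}$$

For distinct vertices $x_1,\dots,x_m$ with $m\ge3$, the product
$$e_{x_mx_1}\,e_{x_{m-1}x_m}\,e_{x_{m-2}x_{m-1}}\cdots e_{x_1x_2}\,e_{x_mx_1}\tag{2}$$
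generates a group with identity $e_{x_mx_1}$. It acts on its image as the cycle $(x_1\,\dots\,x_{m-1})$.

**Lemma 5.** *If $\Gamma$ has a cycle of length at least $4$, then $c(S_\Gamma)\ge n-2$.*

*Proof.* Let $N$ be a subgroup of $S_\Gamma$, with identity $f$ and image $X=Vf$. Call $N$ *good* if some $\rho\in N$ acts on $X$ as a cycle $(x_1\,\dots\,x_m)$, fixing all other points, where $m\ge3$ and $x_1x_2$ is an edge of $\Gamma_X$. By (2), there is a good subgroup of rank $n-1$.

Given a good $N$, we construct a nontrivial subgroup $N'\subseteq fS_\Gamma f$ of rank $|X|-1$ such that
$$N'\subseteq K(\langle N\cup N'\rangle),$$
and such that $N'$ is good if $|X|\ge4$.

Restriction identifies $fS_\Gamma f$ with $M_X$, and we work there. The idempotents $e_{x_ix_{i+1}}$, with indices modulo $m$, belong to $M_X$ and are conjugates of $f'=e_{x_mx_1}$ under $\langle\rho\rangle$. Let $\rho'$ be their product (2). It is a product of idempotents of $\langle N,f'\rangle$, so it lies in $K(\langle N,f'\rangle)$.

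If $m\ge4$ or $|X|=3$, take $N'=\langle\rho'\rangle$.

Otherwise $m=3<|X|$. As $\Gamma_X$ is connected, some further vertex $y$ is adjacent in $\Gamma_X$ to one of $x_1,x_2,x_3$. Applying $\rho$ shows that it is adjacent to all three. Formula (2) for $x_1,y,x_3$ gives the transposition $(x_1\,y)$ in the maximal subgroup at $f'$. Together with $\rho'=(x_1\,x_2)$, it generates a good subgroup $N'\cong\mathrm{Sym}_3$. This group is the normal closure of $\rho'$, so it lies in $K(\langle N\cup N'\rangle)$.

Iterating gives nontrivial groups $N_1,\dots,N_{n-2}$ of ranks $n-1,\dots,2$, whose identities form a decreasing chain. The semigroup $U_i=\langle N_i\cup\dots\cup N_{n-2}\rangle$ is generated by a $\le_{\mathcal L}$-chain, and $U_{i+1}\subseteq K(U_i)$. By (F5), $c(U_1)\ge n-2$. ∎

This is the lower bound in line 2. The other lines follow from it and (1).

**Line 3.** If $v$ has degree at least $4$, then $\Gamma_{V\setminus\{v\}}$ contains $K_4$. Hence $c(S_\Gamma)\ge n-3$.

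Suppose instead that $uvw$ is a triangle in which $u$ and $v$ have neighbours $u'$ and $v'$ outside the triangle. If $u'=v'$, there is a $4$-cycle. Otherwise put $X=V\setminus\{u\}$. In $\Gamma_X$, both $u'$ and $v'$ are adjacent to $v$. By (2), $(v\,w)\in G_X$, so both are also adjacent to $w$. Thus $\Gamma_X$ has a $4$-cycle. So every connected graph with a non-pendant triangle has $c(S_\Gamma)\ge n-3$.

**Line 4.** Let $v$ be the specified vertex. Its neighbours form a triangle in $\Gamma_{V\setminus\{v\}}$, and at least two of them have neighbours outside this triangle. The preceding bound gives $c(S_\Gamma)\ge(n-1)-3$.

**Line 5.** Take a shortest path between two vertices of degree $3$. Each end has two neighbours off the path. These four vertices are distinct, since lines 2 and 3 do not apply. They form a set $X$ with $\Gamma_X=K_4$, so $c(S_\Gamma)\ge2$.

**Line 6.** Here $\Gamma$ is a triangle or has a vertex of degree $3$. So some $\Gamma_X$ is a triangle, and (2) gives a nontrivial group.

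## 5. Theorem B: upper bounds

Let $\tilde S_\Gamma$ be the monoid generated by $S_\Gamma$ and all partial identity maps of $V$. We prove the upper bounds for $\tilde S_\Gamma$, which will also settle the case of digraphs.

### 5.1 Trackers

A *move* is a generator $e_{uv}$ of $S_\Gamma$. For $1\le k<n$, a *placement of defect $k$* is an injection $x:\{1,\dots,n-k\}\to V$. We view it as a position of labelled pebbles, and call its image its *support*. A move $s$ is *legal* for $x$ if $xs$ is injective. A permutation $\sigma\in\mathrm{Sym}_{n-k}$ relabels $x$ to $\sigma x$.

A *tracker of defect $k$* is a complete aperiodic automaton $Q$ over the moves, together with a set $F_q$ of placements of defect $k$ for each state $q$, such that:

**(T1)** Distinct members of $F_q$ have distinct supports. Every $(n-k)$-subset of $V$ is the support of a member of some $F_q$.

**(T2)** For each state $q$ and move $s$, there is a permutation $\sigma(q,s)$ such that $xs\in\sigma(q,s)F_{qs}$ for all $x\in F_q$ for which $s$ is legal.

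The tracker *sees* a vertex $v$ if, for each $q$, all members of $F_q$ agree on whether $v$ is occupied and, if so, by which pebble.

**Lemma 6.** *If $\Gamma$ has trackers of defects $1,\dots,k$, where $1\le k\le n-2$, then $c(\tilde S_\Gamma)\le n-k-1$.*

*Proof.* Let $I$ be the ideal of maps of rank less than $n-k$. By (F4), $c(I)\le n-k-2$. By (F3), it suffices to prove that $c(\tilde S_\Gamma/I)\le1$.

For the tracker $Q$ of defect $i$, let the moves act on $\mathrm{Sym}_{n-i}\times Q$ by
$$(g,q)s=(g\,\sigma(q,s),\,qs).$$
Let the partial identities act trivially. This automaton has complexity at most $1$. Let $\theta$ record the action of a word on all $k$ of these automata.

Suppose that $\theta(w)$ is idempotent, and let $Y\subseteq V$ be the set of periodic points of $w$. If $|Y|<n-k$, a power of $w$ lies in $I$. If $Y=V$, then $w$ is the identity.

Otherwise choose, in the tracker of defect $n-|Y|$, a placement $x\in F_q$ with support $Y$. Write $(1,q)w=(1,q)w^2=(g,q')$. Since $w$ permutes $Y$, no pebble is merged or deleted along $w$ or $w^2$. So $xw,xw^2\in gF_{q'}$ by (T2). Both have support $Y$, so they are equal by (T1). Thus $w$ fixes $Y$ pointwise.

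In every case $w$ is aperiodic in $\tilde S_\Gamma/I$, and (F2) applies. ∎

**Lemma 7.** *Let $1\le k<n$. Suppose that $G_Y$ is trivial when $|Y|>n-k+1$, and has orbits of size at most $2$ when $|Y|=n-k+1$. Then $\Gamma$ has a tracker of defect $k$. It sees every vertex $v$ that is fixed by all $G_Y$ with $v\in Y$ and $|Y|=n-k+1$.*

*Proof.* Consider pairs $(Y,Z)$ with $Z\subset Y$ and $|Y\setminus Z|=1$. Say that $(Y,Z)$ and $(Ys,Zs)$ have the same *type* if $s\in S_\Gamma$ is injective on $Y$. A move that is injective on $Y$ either fixes $Y$ pointwise or slides one pebble to an empty vertex, so it can be undone. Having the same type is therefore an equivalence relation. The pairs $(Y,Y\setminus\{y\})$ and $(Y,Y\setminus\{y'\})$ have the same type exactly when $y$ and $y'$ lie in one $G_Y$-orbit.

A *flag* is a chain $V=Y_0\supset Y_1\supset\dots\supset Y_k$ with $|Y_i|=n-i$. Given a move $s$, put $Y'_0=V$ and, for $i\ge1$,
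$$Y'_i=\begin{cases}Y_is&\text{if $s$ is injective on }Y_{i-1},\\ Y_{i-1}s&\text{otherwise.}\end{cases}$$
A move identifies just one pair of vertices. Hence $|Y'_i|=n-i$, and
$$Y'_i=Y_is\quad\text{whenever $s$ is injective on }Y_i.\tag{3}$$
The pair $(Y'_{i-1},Y'_i)$ is $(Y_{i-1}s,Y_is)$ in the first case. In the second it is $(Y_{i-2}s,Y_{i-1}s)$, or $(V,Vs)$ if $i=1$. So moves act on flags.

Let $\tau_i$ be the type of $(Y_{i-1},Y_i)$. By hypothesis, $\tau_1,\dots,\tau_{i-1}$ determine $Y_0,\dots,Y_{i-1}$ for each $i\le k$. Hence a move either keeps $\tau_i$ or overwrites it. Both the choice and the new value depend only on the move and on $\tau_1,\dots,\tau_{i-1}$.

The action therefore descends to the set $Q$ of type sequences of flags. It is aperiodic: by induction on $i$, the first $i$ coordinates stop changing after $i$ repetitions of any word.

A state $q$ determines $Y=Y_{k-1}$ and a $G_Y$-orbit $O$. The possible sets $Y_k$ are the sets $Y\setminus\{y\}$ with $y\in O$.

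- If $O=\{y\}$, let $F_q$ consist of one placement on $Y\setminus\{y\}$.
- If $O=\{y,y'\}$, take one placement on $Y\setminus\{y\}$, together with the placement obtained from it by transferring the pebble at $y'$ to $y$.

Condition (T1) and the assertion about seen vertices follow at once.

For (T2), note that by (3) a legal image of a member of $F_q$ has the support of a member of $F_{qs}$. This suffices if there is at most one such image. Two distinct images differ in the position of exactly one pebble, so they have the two supports occurring in $F_{qs}$. Given a placement on one of these supports, there is only one placement on the other that differs from it in a single pebble. So one relabelling works for both images. ∎

The groups $G_Y$ are determined in [HNP]. We need only the following cases, which have short direct proofs.

**Lemma 8.**

*(a) If $\Gamma$ has no cycle of length at least $4$ and $|Y|=n-1$, then the orbits of $G_Y$ have size at most $2$. If $\Gamma$ is a tree, this group is trivial.*

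*(b) If $\Gamma$ is a tree of maximum degree at most $3$ and $|Y|=n-2$, then the orbits of $G_Y$ have size at most $2$. Moreover, $G_Y$ fixes every leaf in $Y$ whose neighbour has degree $2$.*

*(c) If $\Gamma$ is a path, every $G_Y$ is trivial.*

*Proof.* (a) All blocks are edges or triangles. Colour each pebble by the block containing the first edge of its shortest path to the empty vertex. A legal move preserves the colour of every pebble, and a block $B$ colours $|B|-1$ pebbles.

(b) If a pebble lies on the path between the two empty vertices, colour it by its own vertex. Otherwise colour it by its neighbouring vertex in the direction of that path. A sliding pebble passes from one case to the other and keeps its colour, and the other colours do not change. A vertex $v$ colours $\deg v-1$ pebbles. A pebble at a leaf is coloured by the neighbour of that leaf.

(c) Every move preserves the order along the path. ∎

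The next lemma adds a pendant triangle.

**Lemma 9.** *Let $\Gamma'$ be a connected graph containing a path $u_0,\dots,u_\ell$, with $\ell\ge1$, in which $u_0$ is a leaf and $u_1,\dots,u_{\ell-1}$ have degree $2$. Obtain $\Gamma$ by adding a vertex $u_{-1}$ adjacent to $u_0$ and $u_1$. Suppose that $k\le\ell+1$ and that $\Gamma'$ has a tracker of defect $k$ that sees $u_0$. Then $\Gamma$ has a tracker of defect $k$. It sees every vertex off the path that the given tracker sees.*

*Proof.* Let $(Q,F'_q)$ be the given tracker. Order the vertices by $u_{-1}<u_0<\dots<u_\ell$, with all other vertices above $u_\ell$. Since $k<\ell+2$, each placement of defect $k$ in $\Gamma$ has a least occupied vertex, and it is one of the $u_i$.

Let $F_q$ consist of the placements $(y,z)$ obtained from some $y\in F'_q$ by adding a last pebble at a vertex $z$ smaller than every vertex occupied by $y$. Condition (T1) and the assertion about seen vertices follow.

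Put $e=e_{u_{-1}u_0}$, and let $\tau$ be the transposition $(u_{-1}\,u_0)$. The four new moves are
$$e,\qquad\tau e\tau,\qquad\tau e_{u_0u_1}\tau,\qquad\tau e_{u_1u_0}\tau.$$
Let $e$ and $\tau$ act trivially on $Q$, so that its transition monoid is unchanged. Condition (T2) is preserved under composition. It therefore suffices to check it for $e$, for $\tau$, and for the moves of $\Gamma'$.

*The move $e$.* When legal, it fixes $(y,z)$ or changes $z$ from $u_{-1}$ to the empty vertex $u_0$. The result lies in $F_q$.

*The map $\tau$.* The given tracker sees $u_0$. If no member of $F'_q$ occupies $u_0$, then $(y,z)\tau=(y,z\tau)\in F_q$. Otherwise all members have the same pebble $i$ at $u_0$, and $z=u_{-1}$. Then $\tau$ acts on all of $F_q$ by exchanging the labels of pebble $i$ and the last pebble.

*A move $s$ of $\Gamma'$.* If $s$ is legal for $(y,z)$, then $ys\in\sigma(q,s)F'_{qs}$. It remains to show that the last pebble is still least. This is clear if $z=u_{-1}$. Otherwise $z$ is on the path. No other pebble can move below $z$, because $u_0,\dots,u_{\ell-1}$ have only their path neighbours in $\Gamma'$. The last pebble could leave the path only from $z=u_\ell$. That would leave all of $u_{-1},\dots,u_\ell$ empty, which is impossible. ∎

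### 5.2 The six cases

**Line 1.** The monoid $\tilde S_\Gamma$ consists of order-preserving partial maps, so it is aperiodic.

**Line 2.** Since $G_V$ is trivial, Lemma 7 gives a tracker of defect $1$. Lemma 6 gives the bound $n-2$. This argument also covers $\Gamma=K_3$, which belongs to line 6 and which we exclude from now on.

**Line 3.** There is no cycle of length at least $4$. Lemmas 7 and 8(a) give trackers of defects $1$ and $2$, so the bound is $n-3$. These two trackers also exist in the remaining cases.

In lines 4–6 the maximum degree is $3$, and the cycles are pairwise disjoint pendant triangles. Delete one vertex of degree $2$ from each triangle, obtaining a tree $T$. Each triangle leaves behind a leaf $u_0$ of $T$ whose neighbour $u_1$ has degree $2$ in $T$.

**Line 4.** The tree $T$ has a vertex of degree $3$, and so has at least four vertices. By Lemmas 7 and 8(a,b), it has a tracker of defect $3$ that sees all the leaves $u_0$. Restore the triangles one at a time, using Lemma 9 with $\ell=2$. The path $u_0,u_1,u_2$ of one triangle does not contain the leaf of another, so the remaining leaves are still seen. Hence $\Gamma$ has trackers of defects $1,2,3$, and the bound is $n-4$.

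**Lines 5 and 6.** Every vertex of degree $3$ that is not in a triangle has at least two leaf neighbours. Join two of them by an edge. This enlarges $\tilde S_\Gamma$ and preserves the number of vertices of degree $3$. We may therefore assume that all such vertices lie in pendant triangles. Then $T$ is a path, and $\Gamma$ has a triangle at both ends (line 5) or at one end (line 6).

By Lemmas 7 and 8(c), $T$ has trackers of every defect, and they see every vertex.

With one triangle, $T$ has $n-1$ vertices. Lemma 9 with $\ell=n-2$ gives trackers of defects $1,\dots,n-2$ on $\Gamma$. Lemma 6 gives the bound $1$.

With two triangles, $T$ has $n-2$ vertices. Apply Lemma 9 at each end in turn, with $\ell=n-4$, so that the path used omits the opposite end of $T$. This gives trackers of defects $1,\dots,n-3$. Lemma 6 gives the bound $2$.

Together with Section 4, this proves the table and shows that $c(\tilde S_\Gamma)=c(S_\Gamma)$ for every connected graph $\Gamma$.

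### 5.3 Digraphs

Let $C$ be a strong component of $D$, with underlying graph $\Gamma(C)$. The arcs inside $C$ generate a copy of $S_{\Gamma(C)}$, because reversing an arc on a directed cycle gives an element of the flow semigroup ([R, Lemma 6.51b]; see also [HNP]). Hence $c(S_D)\ge c(S_{\Gamma(C)})$.

A point that leaves $C$ never returns. So $S_D$ acts on $C$ by partial maps, undefined at the points that leave. Each generator acts as a move or as a partial identity. This gives a homomorphism
$$S_D\to\prod_C\tilde S_{\Gamma(C)}.$$
Every cycle of an element of $S_D$ lies within one strong component. An element with idempotent image is therefore aperiodic. By (F2),
$$c(S_D)\le\max_Cc(\tilde S_{\Gamma(C)})=\max_Cc(S_{\Gamma(C)}).$$
This completes the proof of Theorem B. ∎

## References

[CH] S. Cho and D. T. Huynh, *Finite-automaton aperiodicity is PSPACE-complete*, Theoret. Comput. Sci. 88 (1991), 99–116.

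[HNP] G. Horváth, C. L. Nehaniv and K. Podoski, *The maximal subgroups and the complexity of the flow semigroup of finite (di)graphs*, arXiv:1705.09577 (2017).

[HRS] K. Henckell, J. Rhodes and B. Steinberg, *An effective lower bound for group complexity of finite semigroups and automata*, Trans. Amer. Math. Soc. 364 (2012), 1815–1857.

[K] D. Kozen, *Lower bounds for natural proof systems*, Proc. 18th FOCS (1977), 254–266.

[KR] K. Krohn and J. Rhodes, *Complexity of finite semigroups*, Ann. of Math. 88 (1968), 128–160.

[MR] S. Margolis and J. Rhodes, *Aperiodic flows on finite semigroups II: smallish monoids suffice for complexity 1*, arXiv:2605.19569 (2026).

[MRS] S. Margolis, J. Rhodes and A. Schilling, *Decidability of Krohn–Rhodes complexity for all finite semigroups and automata*, arXiv:2406.18477 (2024). For complexity one, see arXiv:2110.10373.

[N] C. L. Nehaniv, *Maximal subsemigroups of complexity $n$ in transformation monoids of complexity $2n+1$*, arXiv:2612.02521 (2026).

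[PZ] T. Place and M. Zeitoun, *The complexity of separation for levels in concatenation hierarchies*, arXiv:1810.09287 (2018).

[R] J. Rhodes, *Applications of Automata Theory and Algebra*, edited by C. L. Nehaniv, World Scientific, 2010.

[RS] J. Rhodes and B. Steinberg, *The q-theory of Finite Semigroups*, Springer, 2009.
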